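\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\newenvironment{proof}{\paragraph{\it Proof.}}{\hfill$\square$\vskip0.4cm}

\newcommand{\g}{{\mathfrak g}}
\newcommand{\gt}{{\mathfrak t}}
\newcommand{\gs}{{\mathfrak s}}
\newcommand{\gz}{{\mathfrak z}}
\newcommand{\gc}{{\mathfrak c}}
\newcommand{\gl}{{\mathfrak l}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\1}{{\mathbf 1}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\ad}{\mathop{\rm ad}\nolimits}
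\newcommand{\ep}{\varepsilon}

\begin{document}
\title{The Browning--Sawin--Wang conjecture from fibres of the commutator map}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove an asymptotic formula, with a power saving, for the number of commuting
pairs of bounded size in a lattice of a simple Lie algebra. The proof estimates the
Fourier transform of the commuting variety over finite fields through the geometry of
the fibres of the commutator map. As a consequence, the number of commuting pairs of
$n\times n$ integer matrices with entries in $[-T,T]$ is asymptotic to an explicit
constant times $T^{n^2+1}$. This order of magnitude was predicted by Browning, Sawin
and Wang.
\end{abstract}

Let $\g$ be an absolutely simple Lie algebra over $\Q$ of dimension $D$, rank $r\geq 2$
and Coxeter number $h$, so that $D=r(h+1)$. Fix a lattice $\Lambda\subset\g$ and a norm
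on $\g\otimes\R$. Let $v$ be the volume of the unit ball when $\Lambda$ has covolume one,
and put
$$N(T)=\bigl|\{(X,Y)\in\Lambda^2:\ \|X\|,\|Y\|\leq T,\ [X,Y]=0\}\bigr|.$$
This counts integer points on the zero fibre of the moment map of the adjoint
representation. The points of that fibre over finite fields have been studied since
Feit and Fine \cite{FF}. For matrices, the integer points were bounded by Browning,
Sawin and Wang \cite{BSW}.

The fibre has dimension $D+r$. We show that almost all of its integer points lie on the
subvariety of proportional pairs, which has dimension only $D+1$.

\begin{theorem}\label{main}
For every $\ep>0$,
$$N(T)=4v\,\frac{\zeta(D-1)}{\zeta(D)}\,T^D+O\bigl(T^{D-\frac1{h+1}+\ep}\bigr).$$
The linearly independent pairs contribute $O(T^{D-\frac1{h+1}+\ep})$ to $N(T)$.
\end{theorem}

The method is the arithmetic Fourier transform of Hausel \cite{Ha}, which trades a
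moment map equation over a finite field for a character sum weighted by sizes of
kernels. We use it to write each Fourier coefficient of the commuting variety as a sum
over a fibre of the commutator map. Sorting the points of this fibre by their Jordan
decomposition reduces its geometry to that of a torus moment map. The main step,
Proposition~\ref{bad}, shows that the sum has cancellation at all linearly independent
frequencies outside a set of dimension $D$. Poisson summation and an average over primes
then give the theorem.

Our second topic is the number $N_n(T)$ of commuting pairs of $n\times n$ integer
matrices with entries in $[-T,T]$. Browning, Sawin and Wang proved
$T^{n^2+1}\ll N_n(T)\ll T^{n^2+2-2/(n+1)}$ and predicted that the lower bound is the
true order. Chapman and Mudgal \cite{CM} confirmed this for $n=2,3$, with an asymptotic
formula for $n=2$. We deduce from Theorem~\ref{main} that for all $n\geq3$
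\begin{equation}\label{matrices}
N_n(T)=\frac{2(n+3)}{n+1}\,\frac{\zeta(n^2-2)}{\zeta(n^2-1)}\,(2T)^{n^2+1}
+O\bigl(T^{n^2+1-\frac1{n+1}+\ep}\bigr).
\end{equation}
This settles the prediction for every $n$. We know of no earlier proof of it for general
$n$, and of no earlier asymptotic formula for $n\geq 3$.

\paragraph{Attribution.} The plan of reducing modulo a prime, applying Poisson
summation, and combining the Fouvry--Katz stratification \cite{FK} with a bound on the
fibres of the commutator map comes from \cite{BSW}. That bound is proved there for
matrices, and its analogue for the group ${\rm SL}_n$ is due to Larsen and Lu \cite{LL}.
Lemma~\ref{torus} is a standard kind of dimension count for moment maps, and the second
half of Lemma~\ref{count} is a form of Ekedahl's sieve \cite{Ek}. The new ingredients
are the removal of the proportional pairs before taking the transform, the proof of
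Proposition~\ref{flat} in all types, Proposition~\ref{bad}, and the use of the symmetry
of the strata in Lemma~\ref{count}.

\section{Fourier transform of the commuting variety}

\paragraph{Reduction modulo a prime.} Implied constants may depend on $\g$, $\Lambda$,
the norm and $\ep$. Write $\langle\,,\rangle$ for the Killing form and $\Lambda^*$ for
the dual lattice. For large primes $p$ we have a Lie algebra
$\g(\F_p)=\Lambda/p\Lambda=\Lambda^*/p\Lambda^*$ with non-degenerate Killing form. For
every subvariety of $\g$ or $\g^2$ over $\Q$ we fix integral equations, and so speak of
its $\F_p$-points.

We use two standard facts without comment. A bound on fibre dimensions in a family of
finite type which holds in characteristic $0$ also holds in large characteristic, by
constructibility. In such a family a fibre of dimension at most $m$ has $O(p^m)$ points
over $\F_p$.

Let $\gc(X)$ be the centralizer of $X$, so that $[X,\g]=\gc(X)^\perp$. The fibres of the
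commutator map are
$$F_B=\{(X,Z)\in\g^2:\ [X,Z]=B\}.$$
Let $G$ be the adjoint group of $\g$. The connected group $H=G\times\GL_2$ acts
absolutely irreducibly on $\g^2=\g\otimes\Q^2$.

\paragraph{Fourier coefficients as sums over fibres.} Let $V\subset\g^2$ be the locally
closed variety of linearly independent commuting pairs, and let $f$ be the characteristic
function of $V(\F_p)$. With $\psi(x)=e^{2\pi ix/p}$ put
$$\widehat f(A,B)=\sum_{X,Y\in\g(\F_p)}f(X,Y)\,\psi(\langle A,X\rangle+\langle B,Y\rangle).$$
Both $f$ and $\widehat f$ are invariant under $H(\F_p)$.

\begin{proposition}\label{fourier}
Let $p$ be large. If $A,B\in\g(\F_p)$ are linearly independent, then
\begin{equation}\label{indep}
\widehat f(A,B)=p+\sum_{(X,Z)\in F_B(\F_p)}\psi(\langle A,X\rangle).
\end{equation}
If they span the line through $W\neq0$, then
\begin{equation}\label{dep}
\widehat f(A,B)=p-p^D+|F_W(\F_p)|,\qquad
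|F_W(\F_p)|=\sum_{Y\in\g(\F_p)}|\gc(Y)|\,\psi(\langle W,Y\rangle).
\end{equation}
\end{proposition}

\begin{proof}
Let $S(A,B)$ be the transform of the characteristic function of all commuting pairs.
The sum of $\psi(\langle B,Y\rangle)$ over $Y\in\gc(X)$ is $|\gc(X)|$ if $B\in[X,\g]$
and zero otherwise. In both cases it is the number of $Z$ with $[X,Z]=B$. So $S(A,B)$ is
the sum in \eqref{indep}. Computing $S(0,W)$ also by summing over $X$ first gives the
second formula in \eqref{dep}, which is \cite[Proposition 2]{Ha} for the adjoint
representation.

The characteristic function of the dependent pairs is
$\sum_\ell\1_{\g\otimes\ell}-p\,\delta_0$, where $\ell$ runs over the $p+1$ lines in
$\F_p^2$. Its transform is $-p$ at independent pairs and $p^D-p$ at pairs spanning a
line. Subtract this from $S$, and use $\GL_2(\F_p)$ to move a pair spanning a line to
$(0,W)$.
\end{proof}

\paragraph{Strata and their integer points.} We need two published results. The first is
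a case of \cite[Theorem 1.1]{FK}, and the second is the dimension growth theorem of
\cite{Sa}.

\begin{theorem}[Fouvry--Katz]\label{FK}
Let $U\subset\A^M_\Z$ be locally closed with $\dim U_\C\leq d$. There are closed
subschemes $U_1\supset\dots\supset U_M$ of $\A^M_\Z$ with $\dim (U_j)_\C\leq M-j$ such
that, for all primes $p$ and all $\xi\in\F_p^M\setminus U_j(\F_p)$,
$$\sum_{x\in U(\F_p)}\psi(\xi\cdot x)\ll_U p^{(d+j-1)/2}.$$
\end{theorem}

\begin{theorem}[Salberger]\label{Sal}
An integral projective variety over $\Q$ of dimension $d$ and degree at least $2$ has
$O(R^{d+\ep})$ rational points of height at most $R$. The constant depends on the
variety and on $\ep$.
\end{theorem}

The next lemma saves almost a factor $R$ over the trivial bound.

\begin{lemma}\label{count}
Let $\Sigma\subset\g^2$ be a closed $H$-stable subvariety over $\Q$ with
$\dim\Sigma\leq m$, where $D\leq m<2D$. Let $R$ be large and $P\geq R^2$. Let $\nu_p$ be
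the number of $\xi\in(\Lambda^*)^2$ of norm at most $R$ whose reduction lies in
$\Sigma(\F_p)$. Then the average of $\nu_p$ over the primes in $(P,2P]$ is
$O_\Sigma(R^{m-1+\ep})$.
\end{lemma}

\begin{proof}
First count the $\xi$ in $\Sigma(\Q)$. Components of dimension less than $m$ contribute
$O(R^{m-1})$. Every geometric component is $H$-stable. It is therefore a cone, and if it
has dimension $m$ it is not a linear subspace. By Theorem~\ref{Sal} the components of
dimension $m$ contain $O(R^{m-1+\ep})$ primitive points. Since $m\geq3$, the same bound
holds after summing over multiples.

It remains to count the pairs $(p,\xi)$ with $\xi\notin\Sigma(\Q)$. There are
$\gg R^2/\log R$ primes in $(P,2P]$, so the bound $O(R^{m+1})$ will suffice. By Noether
normalization there are linear coordinates $x_1,\dots,x_{2D}$, integral on
$(\Lambda^*)^2$, and polynomials $f_i\in\Z[x_1,\dots,x_m,x_i]$ for $i>m$, which vanish on
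$\Sigma$ and have non-zero constant leading coefficient in $x_i$. The coordinates of
$\xi$ are $O(R)$, so they are determined by their residues modulo $p$. Hence $p$ and
$x_1,\dots,x_m$ leave $O(1)$ choices for $\xi$. Note also that a non-zero integer of
size $R^{O(1)}$ has $O(1)$ prime factors larger than $P$.

If $f_i(\xi)\neq0$ for some $i$, there are $O(R^{m+1})$ choices for $x_1,\dots,x_m,x_i$,
then $O(1)$ for $p$, and then $O(1)$ for $\xi$. Otherwise $\xi$ is one of the $O(R^m)$
common zeros of the $f_i$. Some equation of $\Sigma$ is non-zero at $\xi$, and this
leaves $O(1)$ choices for $p$.
\end{proof}

\section{Fibres of the commutator map}

Until Corollary~\ref{bound} we work over $\C$. Fix a Cartan subalgebra $\gt$ with root
system $\Phi$. Recall that $|\Phi|=rh$ and that the highest root has height $h-1\geq r$.
The {\em support} of $y\in\g$ is the set of roots $\alpha$ for which the coordinate
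$y_\alpha$ is non-zero.

\begin{lemma}\label{torus}
Let $\cO\neq\{0\}$ be an adjoint orbit, and let $\gs\subset\gt$ be the Lie algebra of a
subtorus. Every irreducible component of $\cO\cap\gs^\perp$ has codimension $\dim\gs$ in
$\cO$. At a general point $y$ of each component the map $s\mapsto[s,y]$ is injective on
$\gs$. Moreover $\dim\cO\geq2r$.
\end{lemma}

\begin{proof}
As $\g$ is simple, $\cO$ spans $\g$, so the maximal torus acts faithfully on $\cO$. The
subspace $\gs_y=\gs\cap\gc(y)$ depends only on the support of $y$. Thus finitely many
subspaces occur, and each is the Lie algebra of a subtorus. Fix one of them, $\gs'$, with
torus $S'$. The set $\cO'=\{y\in\cO:\gs_y=\gs'\}$ is open in the smooth fixed locus of
$S'$.

At $y\in\cO'$ write $T_y\cO=T_y\cO'\oplus E$, where $E$ is the sum of the non-trivial
weight spaces of $S'$. The weights of $E$ span $(\gs')^*$, because a subtorus acting
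trivially on $T_y\cO$ acts trivially on the irreducible variety $\cO$. They come in
opposite pairs, because $S'$ preserves the symplectic form of $\cO$. Hence
$\dim E\geq2\dim\gs'$.

Let $\mu:\cO\to\gs^*$ be given by $\mu(y)(s)=\langle y,s\rangle$. The identity
$\langle[x,y],s\rangle=\langle x,[y,s]\rangle$ shows that the image of $d\mu_y$ is the
annihilator of $\gs_y$. Since $\mu$ is $S'$-invariant, $d\mu_y$ kills $E$. So
$\mu|_{\cO'}$ has constant rank $\dim\gs-\dim\gs'$, and
$$\dim(\cO'\cap\gs^\perp)\leq\dim\cO-2\dim\gs'-(\dim\gs-\dim\gs')
=\dim\cO-\dim\gs-\dim\gs'.$$
Every component of $\cO\cap\gs^\perp$ has dimension at least $\dim\cO-\dim\gs$, so the
first two claims follow. Finally, for general $y\in\cO$ the space $[\gt,y]$ is an
isotropic subspace of $T_y\cO$ of dimension $r$.
\end{proof}

We now use the partition of $\g$ into finitely many decomposition classes \cite{BK}. Such
a class is $\cJ=G\cdot(\gz^{\rm reg}+e)$. Here $\gl\supset\gt$ is a Levi subalgebra with
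centre $\gz$, the set $\gz^{\rm reg}$ consists of the elements of $\gz$ with centralizer
$\gl$, and $e\in[\gl,\gl]$ is nilpotent. All elements of $\gz^{\rm reg}+e$ have the same
centralizer $\gc=\gl\cap\gc(e)\supset\gz$, and
\begin{equation}\label{class}
\dim\cJ=D-\dim\gc+\dim\gz.
\end{equation}
The regular semisimple elements form the class with $\gl=\gt$. As $\dim\gz\leq r$, we get
\begin{equation}\label{dims}
\dim V\leq D+r,\qquad \dim\g_{\geq z}\leq D-z+r,
\end{equation}
where $\g_{\geq z}=\{Y\in\g:\dim\gc(Y)\geq z\}$.

\begin{proposition}\label{flat}
If $B\neq0$ then $\dim F_B\leq D$. The locus in $F_B$ where $X$ is not regular
semisimple has dimension less than $D$.
\end{proposition}

\begin{proof}
Let $\cO$ be the orbit of $B$, and fix a class $\cJ$. Consider the variety of pairs
$(X,Z)$ with $X\in\cJ$ and $[X,Z]\in\cO$, which we may assume non-empty. Its fibres over
$\cJ$ have dimension $\dim\gc+\dim(\cO\cap\gc^\perp)$. Its fibres over $\cO$ are all
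isomorphic. By \eqref{class},
$$\dim\{(X,Z)\in F_B:X\in\cJ\}=D+\dim\gz-\bigl(\dim\cO-\dim(\cO\cap\gc^\perp)\bigr).$$
Since $\gc^\perp\subset\gz^\perp$, Lemma~\ref{torus} shows that this is at most $D$.

Suppose that equality holds and $\gl\neq\gt$. Then $\gc^\perp$ contains a component $\cC$
of $\cO\cap\gz^\perp$. The connected Levi subgroup with Lie algebra $\gl$ preserves
$\cC$, so $\gl\cap\cC^\perp$ is an ideal of $\gl$. This ideal contains $\gc$, and
$\gc\cap[\gl,\gl]\neq0$. It therefore contains a simple factor of $\gl$, and with it a
coroot $\alpha^\vee\notin\gz$. Then $\cC\subset(\gz+\C\alpha^\vee)^\perp$, which
contradicts Lemma~\ref{torus}.
\end{proof}

Call a linearly independent pair $(A,B)$ {\em exceptional} if the function
$\langle A,X\rangle$ vanishes on a $D$-dimensional component of $F_B$. The exceptional
pairs form a constructible set defined over $\Q$.

\begin{proposition}\label{bad}
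The set of exceptional pairs has dimension at most $D$.
\end{proposition}

\begin{proof}
Let $(A,B)$ be exceptional, with component $\cC$. For $g\in G$ write $a=g^{-1}A$ and
$b=g^{-1}B$, and let $\cG=\{g\in G:b\in\gt^\perp\}$. The orbit map of $B$ is smooth. So by
Lemma~\ref{torus} every component of $\cG$ has dimension $D-r$, and at its general point
$s\mapsto[s,b]$ is injective on $\gt$. At such a point the $r$ equations of $\cG$ have
independent differentials. Thus $\cG$ is smooth there, and its tangent space, translated
to the identity, is $[\gt,b]^\perp$.

The locus in $F_B$ where $X$ is regular semisimple is the image of
$$\cG\times\gt^{\rm reg}\times\gt\to F_B,\qquad
(g,s,t)\mapsto\bigl(gs,\ g(t+(\ad s)^{-1}b)\bigr),$$
where the inverse is taken on $\gt^\perp$. By Proposition~\ref{flat}, $\cC$ is the closure
of the image of $\cG'\times\gt^{\rm reg}\times\gt$ for some component $\cG'$ of $\cG$.
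Hence $a\in\gt^\perp$ for all $g\in\cG'$. Differentiating this at a general $g\in\cG'$
gives $[\gt,b]^\perp\subset[\gt,a]^\perp$, that is $[\gt,a]\subset[\gt,b]$. So there is a
linear map $\phi:\gt\to\gt$ with $[s,a]=[\phi(s),b]$ for all $s\in\gt$. In coordinates,
$$a_\alpha\,\alpha=b_\alpha\,(\alpha\circ\phi)\qquad(\alpha\in\Phi).$$

It follows that $a_\alpha=0$ whenever $b_\alpha=0$. It also follows that each root in the
support of $b$ is an eigenvector of the transpose of $\phi$, with eigenvalue
$a_\alpha/b_\alpha$. These roots span $\gt^*$, because $s\mapsto[s,b]$ is injective. Thus
the eigenspaces give a decomposition $\gt^*=E_1\oplus\dots\oplus E_k$ into non-zero
subspaces spanned by roots, and
\begin{equation}\label{shape}
b=b_1+\dots+b_k,\qquad a=c_1b_1+\dots+c_kb_k,
\end{equation}
with $c_i\in\C$ and with $b_i\in\gt^\perp$ supported on $\Phi_i=\Phi\cap E_i$. As $a$ and
$b$ are independent, $k\geq2$.

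Let ${\mathcal Y}$ be the set of all pairs \eqref{shape}, taken over the finitely many
such decompositions of $\gt^*$ with $k\geq2$. Each $\Phi_i$ is a proper parabolic
subsystem, so it is conjugate to one generated by a proper subset of the simple roots.
The highest roots of its irreducible factors then have height less than $h-1$, so these
factors have Coxeter number at most $h-1$. Therefore $|\Phi_i|\leq(h-1)\dim E_i$. Since
$k\leq r$, we get
$$\dim{\mathcal Y}\leq r(h-1)+r=D-r.$$
The source of the map $G\times{\mathcal Y}\to\g^2$, $(g,a,b)\mapsto(ga,gb)$, thus has
dimension at most $2D-r$. We have shown that its fibre over an exceptional pair has
dimension at least $\dim\cG'=D-r$. The proposition follows.
\end{proof}

\begin{corollary}\label{bound}
Put $J=D-r-2$. There are closed $H$-stable subvarieties $\Sigma$ and
$\Sigma_1,\dots,\Sigma_J$ of $\g^2$ over $\Q$, with $\dim\Sigma\leq D$ and
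$\dim\Sigma_j\leq2D-j$, such that for all large $p$
\begin{equation}\label{majorant}
|\widehat f\,|\ll p^{(D+r)/2}+\sum_{j=1}^Jp^{(D+r+j)/2}\,\1_{\Sigma_j(\F_p)}
+p^D\,\1_{\Sigma(\F_p)}+p^{D+r}\delta_0.
\end{equation}
\end{corollary}

\begin{proof}
We first ignore $H$-stability, and establish the following bounds.
\begin{enumerate}
\item[(a)] $\widehat f\ll p^{(D+r+j-1)/2}$ outside $\Sigma_j(\F_p)$.
\item[(b)] $\widehat f\ll p^{D}$ outside the origin, and $\widehat f(0)\ll p^{D+r}$.
\item[(c)] $\widehat f\ll p^{D-1}$ outside $\Sigma(\F_p)$.
\end{enumerate}
Together they give \eqref{majorant}, because $(D+r+J)/2=D-1$. Part (a) is
Theorem~\ref{FK} applied to $V$, using \eqref{dims}. Part (b) follows from
Propositions~\ref{fourier} and \ref{flat} and from \eqref{dims}.

For (c), first let $(A,B)$ be independent and outside the reduction of the closure of the
exceptional set. Then $F_B(\F_p)$ has $O(p^D)$ points, and $O(p^{D-1})$ of them satisfy
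$\langle A,X\rangle=0$. The maps $(X,Z)\mapsto(tX,t^{-1}Z)$ with $t\in\F_p^\times$
preserve $F_B$. After averaging \eqref{indep} over $t$, each point with
$\langle A,X\rangle\neq0$ contributes $-1/(p-1)$. Hence $\widehat f(A,B)\ll p^{D-1}$.

Next we treat the dependent pairs. By Lemma~\ref{torus}, a non-zero $Y$ has
$\dim\gc(Y)\leq D-2r$. So \eqref{dep} gives, for $W\neq0$,
$$|F_W(\F_p)|=p^D-p^{D-2r}+\sum_{z=1}^{D-2r}(p^z-p^{z-1})
\sum_{Y\in\g_{\geq z}(\F_p)}\psi(\langle W,Y\rangle).$$
By Theorem~\ref{FK} with $j=1$ and by \eqref{dims}, the inner sums are
$O(p^{(D-z+r)/2})$ for $W$ outside the reduction of a proper closed subvariety
$K\subset\g$. We may assume that $0\in K$. For these $W$,
$$|F_W(\F_p)|=p^D+O(p^{D-r/2}),$$
and as $r\geq2$ we get $\widehat f\ll p^{D-1}$ at the pairs $(cW,W)$ and $(W,0)$. Let
$\Sigma$ be the closure of the union of the exceptional set and the set of pairs $(cW,W)$
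and $(W,0)$ with $W\in K$ and $c$ a scalar. Then (c) holds, and $\dim\Sigma\leq D$ by
Proposition~\ref{bad}.

Finally, replace each of these varieties by the intersection of its translates under
$H(\Q)$. The result is $H$-stable, because $H(\Q)$ is Zariski dense in $H$. Finitely many
translates suffice to form the intersection, and for large $p$ the corresponding elements
reduce to symmetries of $\widehat f$. So (a) and (c) remain true.
\end{proof}

We can now count the commuting pairs.

\paragraph{\it Proof of Theorem~\ref{main}.} Let $N^\circ(T)$ be the contribution of the
independent pairs. For large $T$ put
$$R=T^{(D+1)/(hD)},\qquad P=TR.$$
Since $D\geq8$ and $h\geq3$, we have $T^{1/h}\leq R\leq T^{3/8}$. An independent pair of
norm at most $T$ has a non-zero $2\times2$ minor of size $O(T^2)$. It therefore stays
independent modulo all but $O(1)$ of the primes in $(P,2P]$.

Choose a Schwartz function $w\geq0$ on $(\g\otimes\R)^2$ which is at least $1$ on the
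product of the unit balls and whose Fourier transform $\widehat w$ has compact support.
Up to a constant factor, $N^\circ(T)$ is at most the average over the primes
$p\in(P,2P]$ of
$$\sum_{x\in\Lambda^2}w(x/T)f(x\bmod p)
=(T/p)^{2D}\sum_{\xi\in(\Lambda^*)^2}\widehat w(T\xi/p)\,\widehat f(\xi\bmod p).$$
The equality is Poisson summation on each residue class modulo $p$.

Only the $\xi$ of norm $O(R)$ occur on the right, and of these only $\xi=0$ reduces to the
origin. We insert \eqref{majorant} and apply Lemma~\ref{count}, with a constant multiple
of $R$ in place of $R$. This gives
$$N^\circ(T)\ll R^\ep\Bigl(P^{(D+r)/2}+\sum_{j=1}^JR^{-j-1}P^{(D+r+j)/2}
+R^{-D-1}P^D\Bigr)+R^{-2D}P^{D+r}.$$
We have $P^{1/2}/R\geq R^{1/2}$ and $J\geq4$. So the term with $j=J$ dominates the other
terms of the sum, and also $P^{(D+r)/2}$. Substituting $P=TR$ and $D-r=rh$, we obtain
$$N^\circ(T)\ll R^\ep\bigl(T^{D-1}R^r+T^DR^{-1}\bigr)+T^{D+r}R^{-rh}.$$
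By the choice of $R$ we have $R^{rh}=T^{r+1/(h+1)}$. As $r\leq h-1$, this gives
$R^r\leq T^{h/(h+1)}$. Also $R\geq T^{1/(h+1)}$. Each of the three terms is therefore
$O(T^{D-1/(h+1)+\ep})$.

It remains to count the dependent pairs. A non-zero one has the form $(aW,bW)$ with $a,b$
coprime integers and $W\in\Lambda\setminus\{0\}$, and this expression is unique up to a
common sign. Up to sign there are $4\varphi(m)$ coprime pairs with $\max(|a|,|b|)=m$. The
number of non-zero $W\in\Lambda$ with $\|W\|\leq t$ is $vt^D+O(t^{D-1})$ for all $t>0$. So
the number of dependent pairs is
$$1+\sum_{m\geq1}4\varphi(m)\Bigl(v(T/m)^D+O\bigl((T/m)^{D-1}\bigr)\Bigr)
=4v\,\frac{\zeta(D-1)}{\zeta(D)}\,T^D+O(T^{D-1}).$$
This proves the theorem. \hfill$\square$

\section{Solution of the Browning--Sawin--Wang conjecture}

Recall that $N_n(T)$ counts the pairs of $n\times n$ integer matrices $X,Y$ with entries
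in $[-T,T]$ and $XY=YX$. Taking $X$ to be scalar shows that $N_n(T)\gg T^{n^2+1}$. On the
other side, the commuting pairs form a variety of dimension $n^2+n$, so the trivial bound
is $N_n(T)\ll T^{n^2+n}$. The prediction of \cite{BSW} is the following.

\begin{conjecture}[Browning--Sawin--Wang]\label{conj}
For every $n\geq2$ the function $N_n(T)$ has order of magnitude $T^{n^2+1}$.
\end{conjecture}

The same paper comes within a factor $T$ of this.

\begin{theorem}[Browning--Sawin--Wang]
For $n\geq2$ we have $N_n(T)\ll T^{n^2+2-2/(n+1)}$.
\end{theorem}

In our notation, their argument rests on the analogues of the bounds (a) and (b) for the
whole commuting variety. These two bounds allow Fourier coefficients of size $p^D$ on a
set of dimension $D+r$, and that is the source of the extra power of $T$. The bound (c)
lowers this dimension to $D$.

The two smallest cases of the conjecture were settled in \cite{CM} by elementary methods.

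\begin{theorem}[Chapman--Mudgal]\label{CM}
We have $N_2(T)\sim\frac{10\zeta(2)}{3\zeta(3)}(2T)^5$, and $N_3(T)$ has order of
magnitude $T^{10}$.
\end{theorem}

We now prove \eqref{matrices}. Let $n\geq3$. By monotonicity we may assume that $T$ is an
integer. Take $\g=\mathfrak{pgl}_n$ and $\Lambda=M_n(\Z)/\Z I$, with the quotient of the
maximum norm. Then $D=n^2-1$ and $h=n$. A class in $\Lambda$ has at most $2T+1$
representatives with entries in $[-T,T]$. So by Theorem~\ref{main}, the commuting pairs
with $I,X,Y$ linearly independent contribute
$$O\bigl(T^{n^2+1-\frac1{n+1}+\ep}\bigr).$$

All other pairs of matrices commute, and we count them directly. There are $O(T^2)$ pairs
of scalars. Each remaining pair has image $(aW,bW)$ in $\Lambda^2$, with $a,b$ coprime and
$W\neq0$, uniquely up to sign. Fix $\pm(a,b)$ and write
$$m=\max(|a|,|b|),\qquad \theta m=\min(|a|,|b|).$$
Let $s$ be the difference between the largest and the smallest diagonal entry of $W$. The
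pair $(aW,bW)$ has representatives with entries in $[-T,T]$ exactly when $ms\leq2T$ and
the off-diagonal entries of $W$ lie in $[-T/m,T/m]$. In particular $m\leq2T$. The number
of representatives is then
$$(2T+1-ms)(2T+1-\theta ms).$$

Modulo scalars, the number of integer diagonals with a given $s\geq1$ is
$$(s+1)^n-2s^n+(s-1)^n=n(n-1)s^{n-2}+O(s^{n-3}).$$
The off-diagonal entries can be chosen in $(2\lfloor T/m\rfloor+1)^{n^2-n}$ ways. We
compare the sum over $s$ with an integral, using
$$n(n-1)\int_0^1(1-u)(1-\theta u)u^{n-2}\,du=1-\theta\,\frac{n-1}{n+1}.$$
It follows that $\pm(a,b)$ contributes
$$(2T)^2\Bigl(\frac{2T}m\Bigr)^D\Bigl(1-\theta\,\frac{n-1}{n+1}\Bigr)
+O\bigl(T^2(T/m)^{D-1}\bigr).$$

Over the $4\varphi(m)$ choices of $\pm(a,b)$ with a given $m$, the mean of $\theta$ is
$1/2$. For $m=1$ its values are $0,0,1,1$, and for $m\geq2$ they are symmetric under
$\theta\mapsto1-\theta$. Summing over $m\leq2T$ and completing the series, we find that
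the number of pairs with $I,X,Y$ dependent is
$$\frac{2(n+3)}{n+1}\,\frac{\zeta(D-1)}{\zeta(D)}\,(2T)^{D+2}+O(T^{D+1}).$$
This proves \eqref{matrices}. Together with the case $n=2$ of Theorem~\ref{CM}, it proves
Conjecture~\ref{conj}. \hfill$\square$

\medskip

Setting $n=2$ in the constant of \eqref{matrices} gives the constant of
Theorem~\ref{CM}. We do not claim that our error term is optimal. Block diagonal matrices
$X$ of type $(1,n-1)$, with $Y=X+sE_{11}+tI$, give $\gg T^{n^2-2n+4}$ commuting pairs with
$I,X,Y$ independent when $n\geq3$. We leave the true order of the number of such pairs
open.

\begin{thebibliography}{9}

\bibitem{BK} W.~Borho and H.~Kraft, \"Uber Bahnen und deren Deformationen bei linearen
Aktionen reduktiver Gruppen, {\em Comment. Math. Helv.} {\bf 54} (1979), 61--104.

\bibitem{BSW} T.~Browning, W.~Sawin and V.~Y.~Wang, Pairs of commuting integer matrices,
arXiv preprint, 2024.

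\bibitem{CM} J.~Chapman and A.~Mudgal, On commuting integer matrices, arXiv preprint,
2025.

\bibitem{Ek} T.~Ekedahl, An infinite version of the Chinese remainder theorem,
{\em Comment. Math. Univ. St. Paul.} {\bf 40} (1991), 53--59.

\bibitem{FF} W.~Feit and N.~J.~Fine, Pairs of commuting matrices over a finite field,
{\em Duke Math. J.} {\bf 27} (1960), 91--94.

\bibitem{FK} E.~Fouvry and N.~Katz, A general stratification theorem for exponential
sums, and applications, {\em J. reine angew. Math.} {\bf 540} (2001), 115--166.

\bibitem{Ha} T.~Hausel, Kac's conjecture from Nakajima quiver varieties,
{\em Invent. Math.} {\bf 181} (2010), 21--37.

\bibitem{LL} M.~Larsen and Z.~Lu, Flatness of the commutator map over ${\rm SL}_n$,
{\em Int. Math. Res. Not.} (2021).

\bibitem{Sa} P.~Salberger, Counting rational points on projective varieties,
{\em Proc. London Math. Soc.} {\bf 126} (2023), 1092--1133.

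\end{thebibliography}

\end{document}
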